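\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hs}{\mathbb H}
\newcommand{\B}{\mathbf B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\n}{\mathfrak n}
\newcommand{\nb}{\mathfrak n_{\rm b}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\title[Two-term asymptotics in three dimensions]{Two-term Weyl asymptotics for magnetic Schr\"odinger operators in three-dimensional Lipschitz domains}
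\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the eigenvalues of the semi-classical Schr\"odinger operator with a constant magnetic field in a bounded Lipschitz domain of $\R^3$, under Dirichlet, Neumann, Robin or mixed conditions. The energy is of the order of the Landau levels and may coincide with one of them. We prove the Weyl law with a remainder of the optimal order, and we show that the second term is an integral over the boundary, provided that almost no field line joins two parallel tangent planes and that the half-space models trap no state at the given energy. Neither condition can be dropped. Both hold at every energy for the Dirichlet and Neumann problems when the boundary is real-analytic, or convex and positively curved. For the sum of the eigenvalues no condition is needed. The proof averages over a potential concentrated near the boundary and follows the resulting damped waves along the field lines.
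\end{abstract}

\maketitle

\section{Introduction}

In planar domains, much is known about the effect of the boundary on the number of eigenvalues of a Schr\"odinger operator with a strong magnetic field. Below the lowest Landau level, the number and the energy of the edge states were computed in \cite{Fr,FK} for the Neumann condition, and in \cite{Ka,KN} for the Robin condition. Asymptotics with a boundary term at higher energies are given in \cite{CFFH,Iv2}. Kachmar and Nasrallah \cite{KN} pointed to two further problems: counting eigenvalues exactly at the Landau level, and passing to higher dimensions. In the plane, the first was solved to leading order in \cite{FFGKS}; see \cite{FK2,NA,Ba} for strips, annuli and discs. In three dimensions, Nasrallah \cite{N} treated smooth domains with the Neumann condition and a variable field, at energies strictly below the lowest Landau level. Above that level the volume term is classical \cite{CdV}, and there are sharp results away from the boundary \cite{Iv3}. To our knowledge, the boundary term of the counting function in three dimensions has not been obtained at or above the lowest Landau level, even for smooth convex domains. The purpose of this paper is to obtain it, for a constant field.

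Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain with outward unit normal $\nu$, and let
\[
A(x)=(0,x_1,0),\qquad \B={\rm curl}\,A=(0,0,1).
\]
We fix a closed set $\Gamma_D\subset\partial\Omega$, possibly empty, and a real function $\gamma\in L^\infty(\partial\Omega\setminus\Gamma_D)$. We put $\gamma=\infty$ on $\Gamma_D$. Let $\mathcal P_h$ be the self-adjoint operator given by the quadratic form
\[
\int_\Omega|(-ih\nabla+A)u|^2\,dx+h^{3/2}\int_{\partial\Omega\setminus\Gamma_D}\gamma|u|^2\,dS,\qquad u\in H^1(\Omega),\quad u=0\ \text{a.e. on }\Gamma_D.
\]
The power $h^{3/2}$ is the critical coupling of \cite{KN}. If $e_j(h)$ are the eigenvalues of $\mathcal P_h$, we set
\[
N(\lambda;h)=\#\{j:e_j(h)<\lambda h\},\qquad E(\lambda;h)=\sum_j(\lambda h-e_j(h))_+ .
\]
The Landau levels are $\Lambda_n=2n+1$, $n\ge0$. The integrated density of states of $H_0=(-i\nabla+A)^2$ in $\R^3$ is
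\[
\nb(\lambda)=\frac1{2\pi^2}\sum_{n\ge0}(\lambda-\Lambda_n)_+^{1/2}.
\]
The spectrum of $H_0$ is the half-line $[1,\infty)$, without gaps. This is the main difference with the plane. At energies $\lambda\geq1$, waves cross the domain along the field lines and couple distant parts of the boundary, so that the problem cannot be localized.

To state the result we need the model operators. For $\theta\in[0,\pi/2]$ and a constant $\gamma\in\R\cup\{\infty\}$, let $H_{\theta,\gamma}$ be the operator $(-i\nabla+A)^2$ in the half-space
\[
\Hs_\theta=\{x\in\R^3:x_1\cos\theta+x_3\sin\theta>0\},
\]
with the boundary term $\gamma\int|u|^2dS$ in its form (the Dirichlet condition if $\gamma=\infty$). The diagonal of the kernel of $f(H_{\theta,\gamma})$ depends only on the distance $s$ to the boundary; we denote it by $f(H_{\theta,\gamma})[s]$. The \emph{integrated surface density of states} $\n_{\theta,\gamma}$ is the distribution defined by
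\begin{equation}\label{eq:defn}
\langle\n_{\theta,\gamma},\varphi\rangle=\int_0^\infty\Big(f_\varphi(H_{\theta,\gamma})[s]-\int_\R\varphi\,\nb\,d\lambda\Big)ds,\qquad f_\varphi(\lambda)=\int_\lambda^\infty\varphi,\quad\varphi\in C_c^\infty(\R).
\end{equation}
For $\theta>0$, separation of variables leads to the operator
\[
\cL_{\theta,\gamma}=-\partial_1^2-\partial_3^2+x_1^2\quad\text{in the half-plane }\{d:=x_1\cos\theta+x_3\sin\theta>0\},
\]
with the same boundary condition. We say that $\lambda$ is \emph{trapped} for $(\theta,\gamma)$ if $\theta>0$ and the equation $\cL_{\theta,\gamma}u=\lambda u$, with its boundary condition, has a weak solution $u\neq0$ such that
\[
(1+d)^{-4}u\in L^2,\qquad\partial_3u\in L^2 .
\]
Away from the Landau levels this means that $\lambda$ is an eigenvalue of $\cL_{\theta,\gamma}$. At a Landau level it also covers threshold resonances. No energy is trapped when $\theta=0$.

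We shall prove (Proposition~\ref{prop:n}) that $\n_{\theta,\gamma}$ is a bounded function on a left neighborhood of every $\lambda$, uniformly in $\theta$, and that it has an essential left limit at $\lambda$ if $\lambda$ is not trapped. We denote this limit by $\n_{\theta,\gamma}(\lambda)$. For $\lambda\le1$ it is given by
\begin{equation}\label{eq:low}
\n_{\theta,\gamma}(\lambda)=\frac{\sin\theta}{2\pi}\tr\one_{(-\infty,\lambda)}(\cL_{\theta,\gamma})\quad(\theta>0),\qquad
\n_{0,\gamma}(\lambda)=\frac1{2\pi^2}\sum_j\int_\R(\lambda-\mu_j(\gamma,\xi))_+^{1/2}d\xi,
\end{equation}
where $\mu_j(\gamma,\xi)$ are the eigenvalues of $-\partial_s^2+(s-\xi)^2$ on $\R_+$ with $u'(0)=\gamma u(0)$.

For $p\in\partial\Omega$, let $\theta(p)=\arcsin|\nu(p)\cdot\B|$ be the angle between the field and the boundary. The \emph{chord} through $x\in\Omega$ is the component of $\Omega\cap(x+\R\B)$ containing $x$. Its upper and lower ends are denoted by $p_\pm(x)$. Our main result is the following.

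\begin{thm}\label{thm:main}
Let $\lambda\in\R$. As $h\to0_+$,
\begin{equation}\label{eq:sharp}
N(\lambda;h)=h^{-3/2}|\Omega|\,\nb(\lambda)+\mathcal O(h^{-1}).
\end{equation}
Suppose in addition that
\begin{itemize}
\item[(H1)] $\lambda\le1$, or $\nu(p_+(x))\ne-\nu(p_-(x))$ for almost every $x\in\Omega$;
\item[(H2)] for almost every $p\in\partial\Omega$, $\lambda$ is not trapped for $(\theta(p),\gamma(p))$.
\end{itemize}
Then
\begin{equation}\label{eq:two}
N(\lambda;h)=h^{-3/2}|\Omega|\,\nb(\lambda)+h^{-1}\int_{\partial\Omega}\n_{\theta(p),\gamma(p)}(\lambda)\,dS(p)+o(h^{-1}).
\end{equation}
\end{thm}

The Landau levels are allowed, and nothing is assumed about the set where the field is tangent to the boundary. Condition (H1) takes the place of the non-periodicity of billiard trajectories in the two-term Weyl law without field \cite{Iv1,SV}. It is much easier to check.

\begin{cor}\label{cor:all}
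\begin{enumerate}
\item Condition {\rm(H2)} fails for at most countably many $\lambda$.
\item Consider the Dirichlet or the Neumann problem. Suppose that $\partial\Omega$ is real-analytic, or that $\Omega$ is convex with a $C^2$ boundary of positive Gauss curvature. Then \eqref{eq:two} holds for every $\lambda\in\R$.
\end{enumerate}
\end{cor}

In particular, for the Neumann problem in these domains, the number of eigenvalues below the lowest Landau level satisfies
\[
\lim_{h\to0_+}h\,N(1;h)=\frac1{2\pi}\int_{\partial\Omega}|\nu(p)\cdot\B|\,\tr\one_{(-\infty,1)}(\cL_{\theta(p),0})\,dS(p).
\]
The trace is a positive integer for $0<\theta<\pi/2$ \cite{LP,MT}. Thus the leading term is given by the surface states alone, whereas in the plane it is a bulk term \cite{KN,FFGKS}.

For the sum of the eigenvalues we get a three-dimensional version of the main theorem of \cite{KN}, for a constant field and at all energies.

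\begin{cor}\label{cor:energy}
For every $\lambda\in\R$, without assuming {\rm(H1)} or {\rm(H2)},
\[
E(\lambda;h)=\frac{|\Omega|}{3\pi^2h^{1/2}}\sum_{n\ge0}(\lambda-\Lambda_n)_+^{3/2}+\int_{\partial\Omega}\big\langle\n_{\theta(p),\gamma(p)},\one_{(-\infty,\lambda)}\big\rangle\,dS(p)+o(1).
\]
\end{cor}

The pairing makes sense because $\n_{\theta,\gamma}$ vanishes near $-\infty$ and is bounded on a left neighborhood of $\lambda$. The next example shows that neither hypothesis of Theorem~\ref{thm:main} can be dropped.

\begin{prop}\label{prop:cyl}
Let $\Omega=\{x_1^2+x_2^2<1,\ 0<x_3<1\}$.
\begin{enumerate}
\item For the Dirichlet problem and $1<\lambda<3$, {\rm(H2)} holds, but $hN(\lambda;h)-h^{-1/2}|\Omega|\nb(\lambda)$ has no limit.
\item For the Neumann problem and $\lambda=1$, {\rm(H1)} holds, but $hN(1;h)\to\frac12+\int_{\partial\Omega}\n_{\theta(p),0}(1)\,dS$.
\end{enumerate}
\end{prop}

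Let us describe the proof. We subtract from the operator a potential $tW$ concentrated near the boundary, and average the counting function over $t$. The derivative of this average with respect to the energy is expressed through resolvents in which $t$ is complex, so that the boundary absorbs. These resolvents are locally bounded uniformly in $h$, even at real energies. We decompose them in Landau levels and coherent states, which gives ordinary differential equations on the field lines. The waves reflected back and forth along a chord carry a phase proportional to its length, and under (H1) the contributions of neighboring chords cancel. The averaged remainder is therefore asymptotically equicontinuous in $\lambda$, and it is identified by its weak limit. Finally (H2) allows us to remove the average.

Several ingredients are borrowed. Averaging over a coupling constant is a standard device, see \cite{Si}. Our contour deformation is in the spirit of Pleijel \cite{Pl}. The description by successive reflections is that of the scattering approach to quantization \cite{DS}. Comparison with the tangent half-space at almost every point was used for Lipschitz domains, without field, in \cite{Br,FL}.

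\begin{rem}
Three questions are left open: the extension to variable fields, the form of the oscillating term when (H1) fails, and the uniformity of \eqref{eq:sharp} as $\lambda$ decreases to a Landau level. Our proof gives uniformity on compact subsets of $(-\infty,\Lambda_0]$ and of each $(\Lambda_n,\Lambda_{n+1}]$.
\end{rem}

\section{Preliminaries}

\subsection{Scaling and notation}
Let $L=h^{-1/2}\ge1$ and $\Omega_L=L\Omega$. Then $h^{-1}\mathcal P_h$ is unitarily equivalent to the operator $H_L=(-i\nabla+A)^2$ in $\Omega_L$ with boundary coefficient $\gamma(\cdot/L)$. We fix an integer $m\ge0$ and an interval
\[
J=[\lambda_*,\Lambda_m],\qquad\Lambda_{m-1}<\lambda_*<\Lambda_m\qquad(\Lambda_{-1}=-\infty).
\]
Every energy lies in $(\lambda_*,\Lambda_m]$ for some such choice. The levels $n<m$ are called \emph{open channels} and the others \emph{closed channels}. For $n<m$ and $\re z\in J$ we put $k_n(z)=\sqrt{z-\Lambda_n}$, with positive real part.

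Constants never depend on $L$. In the estimates on $\Omega_L$ they depend only on $J$, on fixed auxiliary functions, on a bound for the finite values of $\gamma$, and on the diameter and Lipschitz character of $\Omega$, unless a point has been fixed. Scalar products are linear in the second entry, $\|\cdot\|_p$ is the Schatten (quasi-)norm, $\nabla_A=\nabla+iA$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

Let $\cD$ be $\Omega_L$ or a half-space, $H$ the corresponding operator and $q$ its form. Functions on $\cD$ are extended by zero. For $x\in\R^3$ we set
\[
d(x)={\rm dist}(x,\partial\cD),\qquad V=\max(1,d)^{-4},\qquad W=V^2 .
\]
Then $|\nabla V|\le4V$ and $V(x)\le C\langle x-y\rangle^4V(y)$. For $\cD=\Omega_L$ we have $|\{d\le b\}|\le C(L^2b+b^3)$, whence
\begin{equation}\label{eq:intV}
\int_{\R^3}V\le CL^2,\qquad\int_{\Omega_L\cap\{d\ge b\}}V\le CL^2b^{-3}\quad(b\ge1).
\end{equation}
The trace and diamagnetic inequalities give $q(u)\ge\frac12\|\nabla_Au\|^2-C\|u\|^2$. By the IMS formula, for real Lipschitz $\psi$,
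\begin{equation}\label{eq:cacc}
\|\nabla_A(\psi u)\|^2\le2\re q(\psi^2u,u)+C\int_\cD(\psi^2+|\nabla\psi|^2)|u|^2 .
\end{equation}

Let $\chi$ be the convolution of the indicator function of $\cD\cap\{d>2\}$ with a fixed radial mollifier supported in the unit ball. It is supported in $\cD\cap\{d\ge1\}$ and equals $1$ on $\cD\cap\{d\ge3\}$. If $(H-z-\zeta W)u=f$ weakly, with $\zeta$ in a bounded set, then in $\R^3$
\begin{equation}\label{eq:cut}
(H_0-z)\chi u=\chi f+V\phi,\qquad\phi=\zeta V\chi u+V^{-1}[H_0,\chi]u,\qquad\|\phi\|\le C(\|Vu\|+\|V\nabla_Au\|).
\end{equation}

\subsection{Landau projectors and coherent states}
Let $\Pi_n$ be the projector on the $n$-th Landau level in $L^2(\R^2)$. We let it act on the first two variables in $\R^3$, so that $H_0\Pi_n=(-\partial_3^2+\Lambda_n)\Pi_n$. Its kernel has Gaussian decay off the diagonal and equals $1/2\pi$ on it. By the Schur test, $\|V\Pi_nV^{-1}\|\le C$ for $n\le m$. For a given $n\le m$, the functions $w_X=\sqrt{2\pi}\,\Pi_n(\cdot,X)$, $X\in\R^2$, are normalized, are magnetic translates of one another, and satisfy
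\begin{equation}\label{eq:coh}
\Pi_n=\frac1{2\pi}\int_{\R^2}|w_X\rangle\langle w_X|\,dX .
\end{equation}
Write $V_X(s)=V(X,s)$ and $W_X=V_X^2$. The decay of $w_X$ gives, for $v\in L^2(\R^2)$,
\begin{equation}\label{eq:slice}
\begin{gathered}
|\langle w_X,V(\cdot,s)v\rangle|\le CV_X(s)\|v\|,\\
|\langle w_X,\chi(\cdot,s)v\rangle|\le C\|(V\chi)(\cdot,s)v\|\times
\begin{cases}V_X(s)^{-1},&(X,s)\in\cD,\\V_X(s),&(X,s)\notin\cD.\end{cases}
\end{gathered}
\end{equation}
In the last case we used that $|Y-X|\ge\max(d(X,s),d(Y,s))$ when $(Y,s)\in\cD$.

\subsection{Vertical segments}
For a compact interval $I\ni0$, let $d_I(x)=\min_{s\in I}d(x+s\B)$. The next lemma bounds the set of segments that pass near the boundary without meeting it. It is all we need to handle tangent fields.

\begin{lem}\label{lem:geom}
For all such $I$ and all $b>0$, $\ |\{x\in\Omega_L:0<d_I(x)\le b\}|\le CL^2b$.
\end{lem}

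\begin{proof}
By scaling we take $L=1$. We may assume $b\le r_0$, with $r_0$ small compared with the size of the boundary charts. For $x$ in the set, the segment $x+I\B$ lies in $\Omega$, so $|I|\le{\rm diam}\,\Omega$. Cutting $I$ into a bounded number of pieces and translating, we may assume $|I|\le r_0$. The segment then lies well inside one of finitely many charts, where $\Omega=\{y_3>F(y')\}$ in rotated coordinates and $d$ is comparable to $y_3-F(y')$. If $(\beta',\beta_3)$ are the coordinates of $\B$, then $d_I$ is comparable to $y_3-\max_{s\in I}(F(y'+s\beta')-s\beta_3)$. So for each $y'$ the variable $y_3$ ranges in an interval of length $Cb$.
\end{proof}

Let $\ell(x)$ be the length of the chord through $x\in\Omega$. By the area formula for the vertical projection of $\partial\Omega$,
\begin{equation}\label{eq:chords}
\int_\Omega\frac{dx}{\ell(x)}\le\int_{\partial\Omega}|\nu\cdot\B|\,dS .
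\end{equation}
The same formula shows that almost every vertical line avoids $\{\nu\cdot\B=0\}$, as well as any given null subset of $\partial\Omega$.

\subsection{Tangent half-spaces}
We call $p\in\partial\Omega$ \emph{regular} if the following holds. In a chart, the graph function is differentiable at $p$, and $p$ is a Lebesgue point of its gradient. Moreover, either $p$ is a density point of $\Gamma_D$, or $p\notin\Gamma_D$ and $p$ is a Lebesgue point of $\gamma$. Almost every point is regular. Let $H_p$ be the operator in $\Hs_p=\{x:\nu(p)\cdot x<0\}$ with coefficient $\gamma(p)$. A rotation about $\B$, a change of gauge and possibly the reflection $x_3\mapsto-x_3$ turn it into $H_{\theta(p),\gamma(p)}$. We abbreviate the pair of indices $\theta(p),\gamma(p)$ to $p$.

\begin{lem}\label{lem:blow}
Let $p$ be regular and $v\perp\nu(p)$. Move $Lp+v$ to the origin by a magnetic translation. Suppose that, along a sequence $L\to\infty$, $u_L$ is bounded in $L^2_{\rm loc}(\R^3)$ and, on each ball, eventually solves $(H_L-z_L-\zeta W)u_L=f_L$ weakly, where $z_L\to z$ and $f_L\rightharpoonup f$ in $L^2(\R^3)$. Then a subsequence converges in $L^2_{\rm loc}(\R^3)$ to a weak solution of $(H_p-z-\zeta W)u=f$. The functions $W$ and $\chi$ converge locally uniformly to those of $\Hs_p$.
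\end{lem}

\begin{proof}
On each ball, the translated domain is the image of $\Hs_p$ under a shear $\Psi_L(y)=(y',y_3+\epsilon_L(y'))$. Here $\epsilon_L$ is uniformly Lipschitz, $\epsilon_L\to0$ locally uniformly, and $\nabla\epsilon_L\to0$ locally in measure. This gives the last assertion. By \eqref{eq:cacc}, $u_L\circ\Psi_L$ is bounded in $H^1$ on bounded parts of $\Hs_p$. A subsequence converges there weakly in $H^1$, and strongly in $L^2$ together with its traces. Since $\Psi_L$ preserves volume, $u_L$ has the same limit in $L^2_{\rm loc}$. The coefficients of the transported form are locally bounded and converge in measure to those of the form of $H_p$, so we can pass to the limit in the weak formulation. If $p\in\Gamma_D$, we use test functions supported inside $\Hs_p$, and the limit has zero trace because $p$ is a density point.
\end{proof}

\subsection{Smooth functions of the operator}

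\begin{lem}\label{lem:local}
Let $U$ be a bounded operator from a Hilbert space into the domain of $H$. Suppose that $HU=UM_0+WUM_1$ with $\|M_0\|,\|M_1\|\le K$. Then
\[
\|\one_{B(x,r)}U\|_1\le C_{K,r}\|\one_{B(x,r+4)}U\|\qquad(x\in\R^3).
\]
\end{lem}

\begin{proof}
Let $B=B(x,r)$ and $B'=B(x,r+1)$, and let $\psi\in C_c^\infty(B')$ equal $1$ on $B$. By \eqref{eq:cacc}, the magnetic $H^1$ norm of $\psi u$ is at most $C(\|\one_{B'}u\|+\|\one_{B'}Hu\|)$. The embedding into $L^2$ of the $H^1(\cD)$ functions supported in $B'$ has singular values $\mathcal O(j^{-1/3})$, uniformly, by magnetic translation and Sobolev extension. H\"older's inequality then gives $\|\one_BU\|_{p'}\le C\|\one_{B'}U\|_p$ with $1/p'=1/p+1/4$. We apply this four times.
\end{proof}

For $|t|\le2$, let $N_L(\lambda,t)$ be the number of eigenvalues of $H_L-tW$ below $\lambda$. Define $\n^t_{\theta,\gamma}$ by \eqref{eq:defn} with $H_{\theta,\gamma}-tW$ in place of $H_{\theta,\gamma}$, and define a positive measure $\mu^t_{\theta,\gamma}$ by
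\[
\int\varphi\,d\mu^t_{\theta,\gamma}=\int_0^\infty\big(W\varphi(H_{\theta,\gamma}-tW)\big)[s]\,ds .
\]

Some properties of the half-space will be deduced from bounded domains. For this purpose we use, with a constant $\gamma$ and $\varrho=(x_1^2+x_2^2)^{1/2}$, the \emph{test domains}
\[
O_\theta=\{\varrho\cos\theta+x_3\sin\theta<1,\ \varrho+|x_3|<4\},\qquad0\le\theta\le\pi/2 .
\]
They are convex and lie between $B(0,1)$ and $B(0,4)$, so they are uniformly Lipschitz. They satisfy (H1), since the radial component of $\nu$ is nonnegative at the upper end of a chord and positive at the lower end. For any function $F$,
\begin{equation}\label{eq:test}
\int_{\partial O_\theta}F(\theta(p))\,dS=c_\theta F(\theta)+c_\theta'F(\pi/4),\qquad c_\theta\ge c>0,\quad0\le c_\theta'\le C .
\end{equation}
Thus an identity or an estimate for these integrals passes first to $F(\pi/4)$ and then, uniformly, to every $F(\theta)$.

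\begin{prop}\label{prop:weak}
The distributions $\n^t_{\theta,\gamma}$ and the measures $\mu^t_{\theta,\gamma}$ are well defined, with bounds uniform in $\theta$ and $t$. For $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:weak}
L^{-2}\int\varphi(\lambda)\big(N_L(\lambda,t)-L^3|\Omega|\nb(\lambda)\big)d\lambda\ \longrightarrow\ \int_{\partial\Omega}\langle\n_p^t,\varphi\rangle\,dS(p),
\end{equation}
and the left side is bounded uniformly in $L$ and $t$. Moreover,
\begin{equation}\label{eq:dt}
\langle\n^{t_2}_{\theta,\gamma}-\n^{t_1}_{\theta,\gamma},\varphi\rangle=\int_{t_1}^{t_2}\!\int\varphi\,d\mu^t_{\theta,\gamma}\,dt .
\end{equation}
\end{prop}

\begin{proof}
The operators are uniformly bounded below, so $f_\varphi$ may be replaced by some $f\in C_c^\infty(\R)$. Lemma~\ref{lem:local}, applied to a spectral projector of $H-tW$, shows that $\|\one_Bf(H-tW)\one_B\|_{1/2}\le C$ for balls $B$ of fixed radius. The same holds for $H_0$.

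Let $B=B(x,1)$ with $x\in\cD$ and $d(x)\ge4$. For bounded non-real $z$, commuting polynomial weights through the free resolvent gives $\|\one_B(H_0-z)^{-1}W\|\le CW(x)|\im z|^{-9}$. Also $\|W^{-1}[H_0,\chi]u\|\le C(\|u\|+\|\nabla_Au\|)$. By \eqref{eq:cut} and the Helffer--Sj\"ostrand formula \cite{DiSj},
\[
\|\one_B(f(H-tW)-f(H_0))\one_B\|\le CW(x).
\]
Since $\|K\|_1^2\le\|K\|\,\|K\|_{1/2}$, we conclude that for every $x\in\R^3$
\begin{equation}\label{eq:diag}
\int_{B(x,1)\cap\cD}\big|f(H-tW)(y,y)-f(H_0)(y,y)\big|\,dy\le CV(x).
\end{equation}
The constant involves finitely many derivatives of $f$. With \eqref{eq:intV}, this proves all the bounds in the statement.

Let $p$ be regular and move $Lp$ to the origin. If $f_L$ converges weakly, Lemma~\ref{lem:blow} shows that $\one_B(H_L-tW-z)^{-1}f_L$ converges strongly to the corresponding function for $H_p$, for every ball $B$. Hence $\one_B(H_L-tW-z)^{-1}$ converges in norm. So does $\one_Bf(H_L-tW)\one_B$, and by interpolation it converges in trace norm. Let $G_L$ be the difference of diagonals in \eqref{eq:diag} for $\Omega_L$, extended by zero, and let $G_p$ be the one for $\Hs_p$. We have shown that $G_L(Lp+\cdot)\to G_p$ in $L^1_{\rm loc}$.

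Fix $b\ge2$ and $0\le\kappa\in C_c(\R^3)$ with $\kappa=1$ on $B(0,b+1)$. The function $\Theta_L(x)=\int_{\partial\Omega_L}\kappa(x-y)\,dS(y)$ is bounded below on $\{d\le b\}$, and
\[
L^{-2}\int_{\{d\le b\}}G_L=\int_{\partial\Omega}\int_{\R^3}\kappa(v)\Big(\frac{\one_{\{d\le b\}}G_L}{\Theta_L}\Big)(Lp+v)\,dv\,dS(p).
\]
At regular points, $\Theta_L(Lp+v)\to\int_{\partial\Hs_p}\kappa(v-y)\,dS(y)$. So the inner integral, which is bounded, tends to $\int_0^bG_p[s]\,ds$. The region $d>b$ contributes $\mathcal O(b^{-3})$ by \eqref{eq:diag} and \eqref{eq:intV}. This proves \eqref{eq:weak}.

The same argument gives $L^{-2}\tr W\varphi(H_L-tW)\to\int_{\partial\Omega}\int\varphi\,d\mu_p^t\,dS$, boundedly in $t$. Since $\partial_t\tr f_\varphi(H_L-tW)=\tr W\varphi(H_L-tW)$, the identity \eqref{eq:dt} holds after integration over $\partial\Omega$. We conclude by \eqref{eq:test}.
\end{proof}

\section{A family of two-dimensional differential operators}\label{sec:model}

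In this section $\theta$ and $\gamma$ are fixed, and constants may depend on them. We write $\cL$, $\n^t$ and $\mu^t$ without indices.

\subsection{Separation of variables}
A Fourier transform in $x_2$ turns $H_{\theta,\gamma}$ into the family $-\partial_1^2-\partial_3^2+(x_1+\xi)^2$. If $\theta>0$, the translation by $\xi(1,-\cot\theta)$ preserves $d$ and maps each fiber to $\cL$. Consequently
\begin{equation}\label{eq:fiber}
f(H_{\theta,\gamma}-tW)[s]=\frac{\sin\theta}{2\pi}\int_{\{d=s\}}f(\cL-tW)(x,x),
\end{equation}
where the integral is with respect to arc-length. If $\theta=0$, a second Fourier transform gives the fibers $-\partial_s^2+(s-\xi)^2-tW+k^2$ on $\R_+$, with the measure $d\xi\,dk/4\pi^2$. Since $\nb=0$ below $1$, these two decompositions prove \eqref{eq:low}.

\subsection{Solutions in the half-plane}
Let $\theta>0$, let $\lambda\in J$, and let $\zeta$ lie in a bounded subset of $\C$. By a \emph{solution} we mean a weak solution of
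\[
(\cL-\lambda-\zeta W)u=0\qquad\text{with}\quad Vu\in L^2 .
\]
Let $\mathsf h_n$ be the normalized Hermite functions, and put $u_n(s)=\langle\mathsf h_n,(\chi u)(\cdot,s)\rangle$ for $s\in\R$. We call $u$ \emph{tame} if $u_m'\in L^2(\R)$.

\begin{lem}\label{lem:chan}
Let $u$ be a solution with $\|Vu\|\le1$. The following bounds are uniform in $\lambda$ and $\zeta$.
\begin{enumerate}
\item $\|V\nabla u\|+\|Vx_1u\|\le C$, and $\|u_n\|_{H^2(\R_-)}\le C$ for $n\le m$. The function $u_>=\chi u-\sum_{n\le m}\mathsf h_n\otimes u_n$ satisfies $\|u_>\|_{H^1}+\|x_1u_>\|\le C$.
\item For $n<m$ there are numbers $a_n,b_n=\mathcal O(1)$ such that, for $s\ge0$,
\[
u_n(s)=a_ne^{-ik_ns}+b_ne^{ik_ns}+\mathcal O(\langle s\rangle^{-7/2}).
\]
This expansion may be differentiated once.
\item If $u$ is tame, then $\|u_m'\|\le C$.
\end{enumerate}
If $\lambda<\Lambda_m$, then $u_m\in H^2(\R)$, so $u$ is tame. If $u$ is tame, then $u_m$ is bounded and
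\begin{equation}\label{eq:flux}
\sum_{n<m}k_n(|a_n|^2-|b_n|^2)=\im\zeta\,\|Vu\|^2 .
\end{equation}
\end{lem}

\begin{proof}
The first bound is \eqref{eq:cacc}, applied to cut-offs of $V$. As in \eqref{eq:cut}, $(-\Delta+x_1^2-\lambda)\chi u=V\phi$ in $\R^2$ with $\|\phi\|\le C$. Hence the tempered functions $u_n$ satisfy
\[
-u_n''+(\Lambda_n-\lambda)u_n=F_n,\qquad F_n(s)=\langle\mathsf h_n,(V\phi)(\cdot,s)\rangle .
\]
For $n>m$ we have $\Lambda_n-\lambda\ge2$. We solve by Fourier transform and sum over $n$ to get the bound on $u_>$.

Since $\theta>0$, we have $V^{\pm1}\le C\langle x_3\rangle^{\mp4}\langle x_1\rangle^4$. Also $V^{-1}\le\langle x_1\rangle^4$ on $\supp\chi\cap\{x_3<0\}$. So for $n\le m$,
\[
\|\langle s\rangle^4F_n\|+\|\langle s\rangle^{-4}u_n\|+\|u_n\|_{L^2(\R_-)}\le C,
\]
and (1) follows. For $n<m$ we deduce $u_n(s)=-k_n^{-1}\int_{-\infty}^s\sin(k_n(s-s'))F_n(s')\,ds'$. This gives (2), with
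\begin{equation}\label{eq:ab}
a_n=\frac1{2ik_n}\int_\R e^{ik_ns}F_n\,ds,\qquad b_n=-\frac1{2ik_n}\int_\R e^{-ik_ns}F_n\,ds .
\end{equation}
If $\lambda<\Lambda_m$, the Fourier transform gives $u_m\in H^2(\R)$. If $\lambda=\Lambda_m$ and $u$ is tame, then $u_m'(s)=\int_s^\infty F_m=\mathcal O(s^{-7/2})$. In both cases $u_m$ is bounded, and integration by parts gives $\|u_m'\|^2\le|\langle u_m,F_m\rangle|\le C$.

Finally, let $\psi$ be smooth and decreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By (1), we may test the equation with $\psi(x_3/T)u$. The imaginary part reads
\[
\frac1T\im\int\psi'(x_3/T)\,\bar u\,\partial_3u=\im\zeta\int\psi(x_3/T)W|u|^2 .
\]
As $T\to\infty$, only the open channels contribute on the left, and we get \eqref{eq:flux}.
\end{proof}

By the lemma, $\partial_3u\in L^2$ if and only if $u$ is tame and all $a_n,b_n$ vanish. For $\lambda<\Lambda_m$ this is equivalent to $u\in L^2$. This justifies the description of trapped energies given in the introduction.

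\subsection{Energies that are not trapped}

\begin{lem}\label{lem:noatom}
Let $\theta\in[0,\pi/2]$, and suppose that $\lambda\in(\lambda_*,\Lambda_m]$ is not trapped. There are $\varepsilon,C>0$ such that, for $0<\eta<\varepsilon$,
\[
0\le\n^{\eta}-\n^{-\eta}\le C\sqrt\eta\qquad\text{on }(\lambda-\varepsilon,\lambda).
\]
\end{lem}

\begin{proof}
\emph{The case $\theta=0$.} Let $\mu_j(\xi,t)$ be the eigenvalues of $-\partial_s^2+(s-\xi)^2-tW$ on $\R_+$, for $|t|\le1$. Those below $\Lambda_m+2$ have $j\le C$. By the usual Agmon estimate, their normalized eigenfunctions $v$ satisfy $\|\langle s-\xi\rangle^4v\|\le C$. Hence $|\partial_t\mu_j|=\|Vv\|^2\le C\langle\xi\rangle^{-8}$. By \eqref{eq:dt}, for $\lambda'<\Lambda_m$,
\[
(\n^\eta-\n^{-\eta})(\lambda')=\frac1{2\pi^2}\sum_j\int_\R\Big[(\lambda'-\mu_j(\xi,t))_+^{1/2}\Big]_{t=-\eta}^{t=\eta}d\xi\le C\sqrt\eta\int_\R\langle\xi\rangle^{-4}d\xi .
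\]

\emph{The case $\theta>0$.} We claim that there are $\varepsilon,c>0$ such that every solution with energy $\lambda'\in(\lambda-\varepsilon,\lambda)$ and $\zeta=t\in(-\varepsilon,\varepsilon)$ satisfies
\begin{equation}\label{eq:obs}
\sum_{n<m}(|a_n|^2+|b_n|^2)\ge c\|Vu\|^2 .
\end{equation}
Otherwise there are solutions $u^{(j)}$, with $\lambda_j\uparrow\lambda$, $t_j\to0$ and $\|Vu^{(j)}\|=1$, whose amplitudes tend to zero. They are tame. By Lemma~\ref{lem:chan}, $|u^{(j)}_m(s)|\le C\langle s\rangle^{1/2}$, and the functions $V\nabla u^{(j)}$, $Vx_1u^{(j)}$ and $\langle x_3\rangle^{-2}u^{(j)}$ are bounded in $L^2$. Since $V=\mathcal O(\langle x_3\rangle^{-4})$ for bounded $x_1$, the sequence $Vu^{(j)}$ is precompact in $L^2$. A limit $u$ is a nonzero solution of $\cL u=\lambda u$. Moreover, $\partial_3u^{(j)}$ is the sum of a sequence bounded in $L^2$ and of one that tends to zero locally. So $\partial_3u\in L^2$ and $\lambda$ is trapped, a contradiction.

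By \eqref{eq:fiber}, $\mu^t(I)=\frac{\sin\theta}{2\pi}\|V\one_I(\cL-tW)\|_2^2$, and this is finite for bounded $I$. Under this Hilbert--Schmidt condition, the expansion in generalized eigenfunctions \cite{PSW} applies. For $\mu^t$-almost every $\lambda'$ it gives generalized eigenfunctions $u_{j,\lambda'}$ with $\sum_j\|Vu_{j,\lambda'}\|^2=1$ such that
\[
\frac{\sin\theta}{2\pi}\varphi(\cL-tW)(x,x)=\int\varphi(\lambda')\sum_j|u_{j,\lambda'}(x)|^2\,d\mu^t(\lambda').
\]
By elliptic regularity they are solutions in our sense. For $\lambda'<\Lambda_m$, Lemma~\ref{lem:chan} gives
\[
\lim_{T\to\infty}\frac1T\int_{\{d<T\}}|u|^2=\frac1{\sin\theta}\sum_{n<m}(|a_n|^2+|b_n|^2).
\]
Let $0\le\varphi\in C_c^\infty(\lambda-\varepsilon,\lambda)$. By \eqref{eq:obs}, Fatou's lemma, \eqref{eq:fiber} and \eqref{eq:diag},
\[
c\int\varphi\,d\mu^t\le\lim_{T\to\infty}\frac1T\int_0^T\varphi(H_{\theta,\gamma}-tW)[s]\,ds=\int\varphi\,\nb'\le C\int\varphi .
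\]
Now \eqref{eq:dt} gives the bound $C\eta$.
\end{proof}

\subsection{Reflection in a half-space}
Let $\mathcal K=\bigoplus_{n<m}\Ran\Pi_n\subset L^2(\R^2)$, with the norm given by $\|a\|_{\mathcal K}^2=\sum_nk_n(\lambda)\|\Pi_na\|^2$.

\begin{lem}\label{lem:refl}
Let $\theta(p)>0$, $\lambda\in J$ and $\im\zeta>0$. There is a linear contraction $S$ on $\mathcal K$ with the following property. Let $u$ be a weak solution of $(H_p-\lambda-\zeta W)u=0$ with $Vu\in L^2$ and $\partial_3\Pi_m\chi u\in L^2$. Then there is $a\in\mathcal K$ such that, for $n<m$ and every Schwartz function $w\in\Ran\Pi_n$,
\begin{equation}\label{eq:refl}
\langle w,(\chi u)(\cdot,s)\rangle=\langle w,a\rangle e^{-ik_n|s|}+\langle w,Sa\rangle e^{ik_n|s|}+o(1)
\end{equation}
as $s\B\to\infty$ inside $\Hs_p$. This expansion may be differentiated once.
\end{lem}

\begin{proof}
We may assume $\Hs_p=\Hs_\theta$. With $\phi$ as in \eqref{eq:cut}, define $\Pi_na$ and $\Pi_nb$ by \eqref{eq:ab}, where now $F_n=\Pi_nV\phi$. These functions are in $L^2(\R^2)$ because $\sup_X\int W_X\,ds<\infty$. The proof of Lemma~\ref{lem:chan}(2), with $w$ in place of $\mathsf h_n$, gives \eqref{eq:refl} with $b$ in place of $Sa$.

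Take the Fourier transform in $x_2$. Almost every fiber of $u$ is, after translation, a tame solution in the half-plane. Its amplitudes are the fibers of $a$ and $b$, up to unimodular factors. By \eqref{eq:flux} and Plancherel's identity, $\|b\|_{\mathcal K}\le\|a\|_{\mathcal K}$. The pairs $(a,b)$ depend linearly on $u$, so they form the graph of a contraction defined on a subspace. We extend it by continuity, and by zero on the orthogonal complement.
\end{proof}

\section{Averaging and the closed channels}

We return to $\Omega_L$. Fix $\omega\in C_c^\infty(-2,2)$ with $\omega\ge0$ and $\int\omega=1$. Put
\[
N_L^\omega(\lambda)=\int\omega(t)N_L(\lambda,t)\,dt,\qquad T_\lambda=V^{-1}(H_L-\lambda)V^{-1}.
\]
For fixed $L$, the function $V^{-1}$ is bounded on $\Omega_L$, and $T_\lambda$ is self-adjoint with compact resolvent. By the variational principle, $N_L(\lambda,t)$ is the number of eigenvalues of $T_\lambda$ below $t$. Hence $N_L^\omega(\lambda)=\tr f_\omega(T_\lambda)$. Since $\partial_\lambda T_\lambda=-W^{-1}$,
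\begin{equation}\label{eq:deriv}
\frac{d}{d\lambda}N_L^\omega(\lambda)=\|U_\lambda\|_2^2,\qquad U_\lambda=V^{-1}\omega(T_\lambda)^{1/2}.
\end{equation}

The next proposition bounds everything in \eqref{eq:deriv} except the open channels. The singularity in the bound is integrable, and this is what allows us to reach the Landau level.

\begin{prop}\label{prop:closed}
For $\lambda\in J$ with $\delta=\Lambda_m-\lambda>0$,
\[
0\le\|U_\lambda\|_2^2-\sum_{n<m}\|\Pi_n\chi U_\lambda\|_2^2\le CL^2\delta^{-3/4}.
\]
\end{prop}

\begin{proof}
Write $U=U_\lambda$. The quantity to be estimated is $\|(1-\chi^2)^{1/2}U\|_2^2+\sum_{n\ge m}\|\Pi_n\chi U\|_2^2$. We have $\|VU\|\le C$ and $H_LU=\lambda U+WUM$, where $M=T_\lambda\one_{[-2,2]}(T_\lambda)$. We cover $\{d\le3\}$ by $CL^2$ unit balls, and Lemma~\ref{lem:local} bounds the first term by $CL^2$. By \eqref{eq:cacc} and \eqref{eq:cut},
\begin{equation}\label{eq:U}
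(H_0-\lambda)\chi U=VQ,\qquad\|Q\|\le C .
\end{equation}
Therefore $\sum_{n>m}\|\Pi_n\chi U\|_2^2\le C\|(H_0+1)^{-1}V\|_2^2\le C\int W\le CL^2$.

It remains to treat $n=m$. Let $\widetilde W=W$ in $\Omega_L$ and $\widetilde W=1$ outside. Let $K_X=-\partial_s^2+\widetilde W(X,\cdot)+\delta$ on $\R$, and define $(Y_Xv)(s)=\langle w_X,(\chi Uv)(\cdot,s)\rangle$, with the coherent states of the level $m$. By \eqref{eq:U} and \eqref{eq:slice}, $K_XY_X=V_XQ_X$ with $\|Q_X\|\le C$. So \eqref{eq:coh} gives
\[
\|\Pi_m\chi U\|_2^2=\frac1{2\pi}\int\|Y_X\|_2^2\,dX\le C\int\|K_X^{-1}V_X\|_2^2\,dX .
\]
Put $G(X,s)=K_X^{-1}(s,s)$. By the maximum principle, $G\le\delta^{-1/2}$ and $0\le K_X^{-1}(s',s)\le G(X,s)e^{-\sqrt\delta|s-s'|}$. Hence
\begin{equation}\label{eq:WG}
\|\Pi_m\chi U\|_2^2\le C\delta^{-1/2}\int_{\R^3}WG^2\le C\delta^{-3/4}\int_{\R^3}WG^{3/2}.
\end{equation}

Let $M_r(x)=\int_{-r}^r\widetilde W(x+s\B)\,ds$. We have $G(X,s)=\sup_f|f(s)|^2/\langle f,K_Xf\rangle$, and $|f(s)|^2\le2|f(s')|^2+2r\|f'\|^2$ for $|s-s'|\le r$. Averaging over $s'$ with the weight $\widetilde W$, we get $G\le2\max(r,1/M_r)$ for every $r>0$. If $G(x)>4r$, it follows that $M_{2r}(x)<1/(2r)$, and hence $M_r(x+s\B)<1/(2r)$ for $|s|\le r$. By Fubini's theorem,
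\[
\int_{\{G>4r\}}W\le\int_{\{M_r<1/(2r)\}}\frac{M_r}{2r}.
\]
Let $r\ge1$ and $I=[-r,r]$. If the segment $x+I\B$ is not contained in $\Omega_L$, then $M_r(x)\ge1$. So on the last domain of integration we have $x\in\Omega_L$ and $d_I(x)>0$, and the integrand is at most $\min(r^{-2},d_I^{-8})$. Lemma~\ref{lem:geom} yields
\[
\int_{\{G>4r\}}W\le CL^2\int_0^\infty\min(r^{-2},b^{-8})\,db\le CL^2r^{-7/4}.
\]
Summing over dyadic $r$ and using \eqref{eq:intV}, we find $\int WG^{3/2}\le CL^2$. We insert this into \eqref{eq:WG}.
\end{proof}

\section{The open channels}

In this section $m\ge1$. We fix $n<m$ and use the coherent states of the level $n$. Let
\[
R=R(z,\zeta)=(H_L-z-\zeta W)^{-1},\qquad\re z\in J,\quad0\le\im z\le2,
\]
where $\zeta$ lies in a fixed bounded subset of the upper half-plane $\C_+$. We write $k=k_n(z)$ and $\Phi(s)=\frac{i}{2k}e^{ik|s|}$, and we let $C_\zeta$ stand for $C/\im\zeta$. For $x=(X,s)$, the distribution $\sigma_x=\chi\,(w_X\otimes\delta_s)$ belongs to the dual of the form domain. Define
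\[
g_X(s,s')=\langle\sigma_{(X,s)},R\,\sigma_{(X,s')}\rangle,\qquad
\cE_n(z,\zeta)=\int_{\R^3}\Big(\langle\sigma_x,R\,\sigma_x\rangle-\frac{i}{2k}\one_{\Omega_L}(x)\Big)dx .
\]
For fixed $L$, the norm of $\sigma_x$ in that dual space is square integrable in $x$. So $\cE_n$ is holomorphic in $z$, up to the real axis.

Let $\widetilde\omega$ be a compactly supported almost analytic extension of $\omega$, symmetric under complex conjugation. We apply the Helffer--Sj\"ostrand formula to $\omega(T_\lambda)$, and use $V^{-1}(T_\lambda-\zeta)^{-1}V^{-1}=R(\lambda,\zeta)$, the identity \eqref{eq:coh} and $\int_{\C_+}\bar\partial\widetilde\omega=-i/2$. This gives
\begin{equation}\label{eq:HS}
\|\Pi_n\chi U_\lambda\|_2^2=\frac{L^3|\Omega|}{4\pi^2k_n(\lambda)}+\frac1{\pi^2}\re\int_{\C_+}\bar\partial\widetilde\omega(\zeta)\,\cE_n(\lambda,\zeta)\,d^2\zeta .
\end{equation}
For $\lambda<\Lambda_m$, the first terms on the right add up to $L^3|\Omega|\nb'(\lambda)$.

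\subsection{Uniform bounds}

\begin{lem}\label{lem:point}
Let $u=R\sigma_{(X,s')}$. Then $\|Vu\|+\|V\nabla_Au\|\le C_\zeta$ and $|g_X(s,s')|\le C_\zeta$. If $(X,s)\notin\Omega_L$, then $|g_X(s,s')|\le C_\zeta V_X(s)$. Moreover,
\begin{equation}\label{eq:ode}
(-\partial_s^2-k^2)g_X(\cdot,s')=\|\chi(\cdot,s')w_X\|^2\delta_{s'}+F,\qquad\|F/V_X\|\le C_\zeta .
\end{equation}
The same equation holds with the two variables exchanged.
\end{lem}

\begin{proof}
Put $y=g_X(\cdot,s')$ and $\mathsf M=1+\|Vu\|$. By the one-dimensional Sobolev inequality, $|\langle\sigma_{(X,s')},Wu\rangle|\le C(\|Vu\|+\|\nabla_A(Vu)\|)$. So \eqref{eq:cacc} with $\psi=V$ gives $\|V\nabla_Au\|\le C\mathsf M$. By \eqref{eq:cut} and \eqref{eq:slice}, $y$ satisfies the equation in \eqref{eq:ode}, with $\|F/V_X\|+\|V_Xy\|\le C\mathsf M$.

Fix $s_0\in\R$, and let $\psi(s)=\psi_0(\int_{s_0}^sW_X)$, where $\psi_0\in C_c^\infty(-1,1)$ and $\psi_0(0)=1$. Then $|\psi'|+|\psi''|\le CW_X$ and $\int_{\supp\psi}W_X\le2$. Since $y$ has compact support,
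\[
\psi y=\Phi*\big(\psi(-y''-k^2y)-2(\psi'y)'+\psi''y\big).
\]
The functions $\Phi$ and $\Phi'$ are bounded. By the Cauchy--Schwarz inequality,
\[
|y(s_0)|\le C+C\int_{\supp\psi}(|F|+W_X|y|)\le C\mathsf M .
\]
On the other hand, testing the equation for $u$ with $u$ and taking imaginary parts gives $\im\zeta\,\|Vu\|^2\le|y(s')|$. Therefore $\mathsf M\le C_\zeta$. The bound outside $\Omega_L$ follows from \eqref{eq:slice} and the Sobolev inequality. For the second variable, we apply the same argument to $R^*=R(\bar z,\bar\zeta)$.
\end{proof}

\subsection{Reduction to the chords}

\begin{prop}\label{prop:chord}
There is $c>0$ such that, for $0<\im z\le2$,
\[
|\cE_n(z,\zeta)|\le C_\zeta\Big(L^2(\im z)^{-1/4}+L^3\,\Psi(L\im z)\Big),\qquad\Psi(\tau)=\int_\Omega e^{-c\tau\ell(x)}dx .
\]
\end{prop}

By \eqref{eq:chords}, $\Psi$ is integrable on $\R_+$. As it is decreasing, $\tau\Psi(\tau)$ is bounded and tends to zero at infinity.

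\begin{proof}
Let $\kappa=\im k$, which is comparable to $\im z$, and let $b=3(\im z)^{-1/4}\ge2$. By Lemma~\ref{lem:point}, the complement of $\Omega^b=\Omega_L\cap\{d>b\}$ contributes at most $C_\zeta L^2b$ to $\cE_n$.

Fix $X$ and a component $I=(\alpha,\beta)$ of $\{s:(X,s)\in\Omega^b\}$. Put $I'=[\alpha-1,\beta+1]$, and
\[
f_+(s)=e^{ik(s-\alpha)},\qquad f_-(s)=e^{ik(\beta-s)},\qquad\epsilon_I(s)=\int_{I'}e^{-\kappa|s-s_1|}V_X(s_1)\,ds_1 .
\]
Choose a fixed $s_*\in(0,1]$ so small that $\sin(ks_*)$ stays away from zero. There is a linear combination $\mathcal A_+f$ of $f(\alpha)$ and $f(\alpha-s_*)$, with bounded coefficients, such that $\mathcal A_+f_+=1$ and $\mathcal A_+f_-=0$. Define $\mathcal A_-$ symmetrically at $\beta$. Suppose that $-f''-k^2f$ is a measure $\mathsf F$ on $I'$. Then $f-\Phi*\mathsf F$ is a combination of $f_+$ and $f_-$. Applying $\mathcal A_\pm$ and using the triangle inequality in the exponents, we get
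\begin{equation}\label{eq:exp}
\Big|f(s)-\sum_\pm(\mathcal A_\pm f)f_\pm(s)\Big|\le C\int_{I'}e^{-\kappa|s-s_1|}\,|\mathsf F|(ds_1),\qquad s\in I .
\end{equation}

Consider $\widetilde g(s,s')=g_X(s,s')-\Phi(s-s')$ on $I'\times I'$. There $0\le1-\|\chi(\cdot,s')w_X\|^2\le CV_X(s')$. By Lemma~\ref{lem:point}, $|\widetilde g|\le C_\zeta$, and in each variable $\widetilde g$ solves the above equation with $|\mathsf F|([s_1,s_1+1])\le C_\zeta V_X(s_1)$. We apply \eqref{eq:exp} in the first variable, and then in the second variable to $\mathcal A_\pm\widetilde g(\cdot,s')$. For $s\in I$ this gives
\[
\widetilde g(s,s)=c_1f_+(s)^2+c_2f_-(s)^2+c_3e^{ik|I|}+\mathcal O(C_\zeta\epsilon_I(s)),\qquad|c_j|\le C_\zeta .
\]
We now integrate over $I$, sum over the components and integrate over $X$.

The first two terms oscillate: $|\int_If_\pm^2|\le C\min(1,|I|)$. This minimum is the length of $I\cap(\beta-1,\beta)$, a set on which $d\le b+1$. So these terms contribute at most $C_\zeta L^2b$. By \eqref{eq:intV}, the error terms contribute at most $C_\zeta\kappa^{-1}L^2b^{-3}\le C_\zeta L^2b$.

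If $I(x)$ is the component through $x$, the third term contributes at most $C_\zeta$ times
\[
\int_{\Omega^b}e^{-\kappa|I(x)|}dx=\int_0^\infty\kappa e^{-\kappa r}\,\big|\{x\in\Omega^b:|I(x)|\le r\}\big|\,dr .
\]
If $|I(x)|\le r$, then $d_{[0,r]}(x)\le b$ and $d_{[-r,0]}(x)\le b$. By Lemma~\ref{lem:geom}, both distances vanish outside a set of volume $CL^2b$. When both vanish, the chord of $\Omega_L$ through $x$ has length at most $2r$. So the integral is at most $CL^2b+L^3\int_\Omega e^{-\kappa L\ell(x)/2}dx$.
\end{proof}

\subsection{Cancellation between neighboring chords}
When $\im z$ is of order $1/L$, Proposition~\ref{prop:chord} gives only $\cE_n=\mathcal O(L^3)$. In this range a wave completes its round trips along a chord before it is damped. This is the only place where (H1) is used.

\begin{prop}\label{prop:osc}
Assume $\nu(p_+(x))\ne-\nu(p_-(x))$ for almost every $x\in\Omega$. For fixed $\lambda\in J$, $\tau>0$ and $\zeta\in\C_+$,
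\[
\cE_n(\lambda+i\tau/L,\zeta)=o(L^3)\qquad(L\to\infty).
\]
\end{prop}

\begin{proof}
Put $z_L=\lambda+i\tau/L$. For almost every $x\in\Omega$, the points $p_\pm=p_\pm(x)$ are regular, and their normals $\nu_\pm$ satisfy $\pm\nu_\pm\cdot\B>0$ and $\nu_+\ne-\nu_-$. Fix such an $x$. Let $S_\pm$ be the contractions of Lemma~\ref{lem:refl} at $p_\pm$.

\emph{Step 1. The round-trip equations.} For $Z_\pm=(Z_{\pm,j})_{j<m}$ in the open unit polydisc, let $Z_\pm$ act on $\mathcal K$ as $\sum_jZ_{\pm,j}\Pi_j$. Put $\mathsf e=\frac{i}{2k_n(\lambda)}w_0$, where $w_0$ is the coherent state centered at $X=0$. The system
\begin{equation}\label{eq:round}
a_+=Z_+(\mathsf e+Z_-S_-a_-),\qquad a_-=Z_-(\mathsf e+Z_+S_+a_+)
\end{equation}
has a unique solution, given by a Neumann series. The function
\[
\mathcal G(Z_+,Z_-)=\langle w_0,Z_+S_+a_++Z_-S_-a_-\rangle
\]
is holomorphic in the polydisc, and $\mathcal G(0,0)=0$. For $v\in\R^3$ put
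\[
l_\pm=L|p_\pm-x|-\frac{\nu_\pm\cdot v}{|\nu_\pm\cdot\B|},\qquad
Z^L_{\pm,j}(v)=\exp\Big(ik_j(\lambda)l_\pm-\frac{\tau|p_\pm-x|}{2k_j(\lambda)}\Big).
\]
Thus $Z^L_{\pm,j}(v)=e^{ik_j(z_L)l_\pm}+o(1)$. We claim that for each fixed $v$,
\begin{equation}\label{eq:claim}
\langle\sigma_{Lx+v},R(z_L,\zeta)\sigma_{Lx+v}\rangle=\frac{i}{2k_n(\lambda)}+\mathcal G(Z_+^L(v),Z_-^L(v))+o(1).
\end{equation}

\emph{Step 2. Limits at the two ends.} To prove \eqref{eq:claim} we may pass to subsequences, so we assume $Z^L_\pm(v)\to Z_\pm$. Move $Lx+v$ to the origin by a magnetic translation, and let $u_L=R\sigma_0$. By Lemma~\ref{lem:point} and \eqref{eq:cut},
\begin{equation}\label{eq:uL}
(H_0-z_L)\chi u_L=\chi^2(w_0\otimes\delta_0)+V\phi_L,\qquad\|Vu_L\|+\|V\nabla_Au_L\|+\|\phi_L\|\le C .
\end{equation}
The origin is at a distance of order $L$ from the boundary, so $\chi^2(\cdot,0)w_0=w_0+\mathcal O(L^{-\infty})$. Also $\Pi_mw_0=0$ and $\|(\chi u_L)(\cdot,0)\|\le CL^4$. We pair \eqref{eq:uL} with $\Pi_m\chi u_L$ and take real parts. Since $\lambda\le\Lambda_m$,
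\[
\|\partial_3\Pi_m\chi u_L\|^2\le\|V\Pi_m\chi u_L\|\,\|\phi_L\|+o(1)\le C .
\]
The point $Lx+v\pm l_\pm\B$ differs from $Lp_\pm$ by a fixed vector orthogonal to $\nu_\pm$. By Lemma~\ref{lem:blow}, along a subsequence, $u_L(\cdot\pm l_\pm\B)$ converges locally to a solution $u_\pm$ in $\Hs_{p_\pm}$. By the bounds above, $u_\pm$ satisfies the hypotheses of Lemma~\ref{lem:refl}. Let $a_\pm\in\mathcal K$ be the amplitudes which that lemma provides.

\emph{Step 3. Propagation along the chord.} Let $j<m$, let $w\in\Ran\Pi_j$ be a Schwartz function, and put $k=k_j(z_L)$ and $y(s)=\langle w,(\chi u_L)(\cdot,s)\rangle$. By \eqref{eq:uL},
\[
-y''-k^2y=(\langle w,w_0\rangle+o(1))\delta_0+F_L,\qquad\|F_L/V(0,\cdot)\|\le C .
\]
The chord is transversal to the boundary at its ends and does not meet it elsewhere. So $d(s\B)\ge c\min(l_+-s,\,l_-+s)-C$ on $(-l_-,l_+)$. It follows that the $L^1$ norm of $F_L$ on $(-l_-+K,\,l_+-K)$ is $\mathcal O(K^{-7/2})$, uniformly in $L$.

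Write $y=y^\uparrow+y^\downarrow$, with $y^{\uparrow}=\frac12(y+y'/ik)$ and $y^{\downarrow}=\frac12(y-y'/ik)$. Then
\[
(e^{-iks}y^\uparrow)'=\frac{i}{2k}e^{-iks}(-y''-k^2y),\qquad(e^{iks}y^\downarrow)'=-\frac{i}{2k}e^{iks}(-y''-k^2y),
\]
and the exponentials are bounded on the chord. The functions $y(\cdot\pm l_\pm)$ are bounded in $H^2_{\rm loc}$, so they converge in $C^1_{\rm loc}$ to $\langle w,(\chi u_\pm)(\cdot,s)\rangle$. We integrate from $\pm(l_\pm-K)$ to $0^\pm$, let $L\to\infty$ and then $K\to\infty$, and use \eqref{eq:refl}. This gives
\begin{align*}
y^\uparrow(0^+)&\to\langle w,Z_+^{-1}a_+\rangle,&y^\downarrow(0^+)&\to\langle w,Z_+S_+a_+\rangle,\\
y^\downarrow(0^-)&\to\langle w,Z_-^{-1}a_-\rangle,&y^\uparrow(0^-)&\to\langle w,Z_-S_-a_-\rangle .
\end{align*}
The jumps of $y^\uparrow$ and $y^\downarrow$ at $0$ tend to $\langle w,\mathsf e\rangle$ and $-\langle w,\mathsf e\rangle$ respectively. Since $w$ is arbitrary, $(a_+,a_-)$ solves \eqref{eq:round}. For $w=w_0$ we find $y(0)\to\langle w_0,\mathsf e\rangle+\mathcal G(Z_+,Z_-)$, which is \eqref{eq:claim}.

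\emph{Step 4. Averaging over $v$.} The function $\mathcal G$ does not depend on $v$, and its Taylor series at the points $Z^L_\pm(v)$ converges absolutely, uniformly in $L$ and $v$. As a function of $v$, each of its monomials is a multiple of $\exp(-i(\alpha_+\nu_++\alpha_-\nu_-)\cdot v)$, where $\alpha_\pm\ge0$ are independent of $L$ and not both zero. Since $\nu_+\ne-\nu_-$, this frequency does not vanish. Therefore
\[
\lim_{r\to\infty}\limsup_{L\to\infty}\Big|\frac1{|B(0,r)|}\int_{B(0,r)}\Big(\langle\sigma_{Lx+v},R\,\sigma_{Lx+v}\rangle-\frac{i}{2k_n(z_L)}\Big)dv\Big|=0
\]
for almost every $x\in\Omega$. By Lemma~\ref{lem:point} these averages are uniformly bounded, and for fixed $r$ their integral over $x\in\Omega$ equals $L^{-3}\cE_n(z_L,\zeta)+\mathcal O(L^{-1})$. The proposition follows by Fatou's lemma and dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

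We introduce the normalized remainders and the averaged surface density,
\[
\rho_L=\frac{N_L(\cdot,0)-L^3|\Omega|\nb}{L^2},\qquad\rho_L^\omega=\frac{N_L^\omega-L^3|\Omega|\nb}{L^2},\qquad\n^\omega_{\theta,\gamma}=\int\omega(t)\,\n^t_{\theta,\gamma}\,dt .
\]
Note that (H1) is the same condition for all $\lambda\in J$.

\subsection{The averaged remainder}

\begin{prop}\label{prop:avg}
We have $|\rho_L^\omega|\le C$ on $J$. In the interior of $J$, each $\n^\omega_{\theta,\gamma}$ is a function whose norm in $C^{1/4}(J)$ is bounded uniformly for $\theta\in[0,\pi/2]$ and $\gamma\in[-M,M]\cup\{\infty\}$, for every $M$. Under {\rm(H1)},
\begin{equation}\label{eq:avg}
\lim_{L\to\infty}\rho_L^\omega(\lambda)=\int_{\partial\Omega}\n_p^\omega(\lambda)\,dS(p)\qquad(\lambda\in J).
\end{equation}
\end{prop}

\begin{proof}
Let $\lambda_1<\lambda_2$ be in $J$ and put $\delta=\lambda_2-\lambda_1$. By \eqref{eq:deriv}, Proposition~\ref{prop:closed} and \eqref{eq:HS},
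\[
|\rho_L^\omega(\lambda_2)-\rho_L^\omega(\lambda_1)|\le C\delta^{1/4}+\sum_{n<m}\int_{\C_+}|\bar\partial\widetilde\omega(\zeta)|\,\Big|L^{-2}\int_{\lambda_1}^{\lambda_2}\cE_n(\lambda,\zeta)\,d\lambda\Big|\,d^2\zeta .
\]
If $m\ge1$, then $\delta\le2$. We replace the segment $[\lambda_1,\lambda_2]$ by the other three sides of the square above it. By Proposition~\ref{prop:chord}, the top side contributes at most $C_\zeta(\delta^{3/4}+L\delta\,\Psi(L\delta))$ to the inner term. For any $T\ge0$, the parts of the vertical sides where $\im z\ge T/L$ contribute at most $C_\zeta(\delta^{3/4}+\int_T^\infty\Psi)$. Since $|\bar\partial\widetilde\omega(\zeta)|\le C\im\zeta$, the choice $T=0$ shows that the oscillation of $\rho_L^\omega$ on $J$ is bounded. Its integral against a test function is bounded by Proposition~\ref{prop:weak}. Hence $|\rho_L^\omega|\le C$ on $J$.

The remaining parts of the vertical sides contribute at most
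\[
\sum_{j=1}^2\int_0^TL^{-3}|\cE_n(\lambda_j+i\tau/L,\zeta)|\,d\tau .
\]
The integrand is at most $C_\zeta$ by Lemma~\ref{lem:point}. Under (H1) it tends to zero, by Proposition~\ref{prop:osc}. Letting $L\to\infty$ and then $T\to\infty$, we obtain
\begin{equation}\label{eq:equi}
\limsup_{L\to\infty}|\rho_L^\omega(\lambda_2)-\rho_L^\omega(\lambda_1)|\le C|\lambda_2-\lambda_1|^{1/4}.
\end{equation}

Let $\lambda\in J$, and let $\varphi\ge0$ be a test function of integral one, supported in $J$ within distance $\varepsilon$ of $\lambda$. By \eqref{eq:equi} and Fatou's lemma, $\limsup_L|\rho_L^\omega(\lambda)-\int\varphi\rho_L^\omega|\le C\varepsilon^{1/4}$. The integrals $\int\varphi\rho_L^\omega$ converge by \eqref{eq:weak}. So under (H1), $\rho_L^\omega$ converges pointwise on $J$. Its limit has norm at most $C$ in $C^{1/4}(J)$, and it represents the distribution $\int_{\partial\Omega}\n_p^\omega\,dS$ in the interior of $J$.

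We apply this to the test domains $O_\theta$, for which the constants are uniform. By \eqref{eq:test} we get the assertion about $\n^\omega_{\theta,\gamma}$. For a general $\Omega$, both sides of \eqref{eq:avg} are now continuous on $J$ and agree as distributions. So they are equal.
\end{proof}

\subsection{Removing the average}
For $0<\eta<1$, choose weights $\omega_-^\eta$ and $\omega_+^\eta$ as above, supported in $(-\eta,0)$ and $(0,\eta)$ respectively. The function $N_L(\lambda,t)$ increases with $t$, and so does $\n^t_{\theta,\gamma}$ by \eqref{eq:dt}. Hence
\begin{equation}\label{eq:sandwich}
\rho_L^{\omega_-^\eta}\le\rho_L\le\rho_L^{\omega_+^\eta},\qquad
\n^{-\eta}_{\theta,\gamma}\le\n^{\omega_-^\eta}_{\theta,\gamma}\le\n_{\theta,\gamma}\le\n^{\omega_+^\eta}_{\theta,\gamma}\le\n^{\eta}_{\theta,\gamma}.
\end{equation}

\begin{prop}\label{prop:n}
In the interior of $J$, $\n_{\theta,\gamma}$ and $\n_{\theta,\gamma}^{\omega_\pm^\eta}$ are functions bounded uniformly in $\eta$, $\theta$ and $\gamma\in[-M,M]\cup\{\infty\}$. If $\lambda\in(\lambda_*,\Lambda_m]$ is not trapped for $(\theta,\gamma)$, then the essential left limit $\n_{\theta,\gamma}(\lambda)$ exists and equals $\lim_{\eta\to0}\n_{\theta,\gamma}^{\omega_\pm^\eta}(\lambda)$.
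\end{prop}

\begin{proof}
All these distributions lie between $\n^{\omega_1}_{\theta,\gamma}$ and $\n^{\omega_2}_{\theta,\gamma}$, for fixed weights $\omega_1$ and $\omega_2$ supported in $(-2,-1)$ and $(1,2)$. So the first assertion follows from Proposition~\ref{prop:avg}. By \eqref{eq:sandwich} and Lemma~\ref{lem:noatom}, the two continuous functions $\n_{\theta,\gamma}^{\omega_\pm^\eta}$ enclose $\n_{\theta,\gamma}$ and differ by at most $C\sqrt\eta$ on $(\lambda-\varepsilon,\lambda]$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $J$ with $\lambda\in(\lambda_*,\Lambda_m]$. By \eqref{eq:sandwich} with $\eta=1/2$ and Proposition~\ref{prop:avg}, $|\rho_L|\le C$ on $J$. Since $L^2=h^{-1}$, this is \eqref{eq:sharp}. Under (H1), \eqref{eq:sandwich} and \eqref{eq:avg} give
\[
\int_{\partial\Omega}\n_p^{\omega_-^\eta}(\lambda)\,dS\le\liminf_{L\to\infty}\rho_L(\lambda)\le\limsup_{L\to\infty}\rho_L(\lambda)\le\int_{\partial\Omega}\n_p^{\omega_+^\eta}(\lambda)\,dS .
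\]
Let $\eta\to0$. By (H2), Proposition~\ref{prop:n} and dominated convergence, both outer terms tend to $\int_{\partial\Omega}\n_p(\lambda)\,dS$. This proves \eqref{eq:two}.
\end{proof}

\section{Proof of Corollaries~\ref{cor:all} and \ref{cor:energy}}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
(1) The measure $\int_{\partial\Omega}\mu_p^0\,dS(p)$ is locally finite by Proposition~\ref{prop:weak}. If $\lambda$ is trapped at $p$ and is not a Landau level, then it is an eigenvalue of $\cL_{\theta(p),\gamma(p)}$, and so an atom of $\mu_p^0$ by \eqref{eq:fiber}. Thus each $\lambda$ that violates (H2) is a Landau level or an atom of a fixed locally finite measure.

(2) Let $\gamma\in\{0,\infty\}$ and fix $\lambda$. We first show that $\lambda$ is trapped for at most countably many $\theta\in(0,\pi/2)$. The substitution $s=x_3\tan\theta$ maps the half-plane to $\{x_1+s>0\}$. Up to a constant factor, it maps the form of $\cL_{\theta,\gamma}-\lambda$ to
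\[
\int\big(|\partial_1u|^2+(x_1^2-\lambda)|u|^2+\tan^2\theta\,|\partial_su|^2\big)\,dx_1ds .
\]
Let $u$ and $\widetilde u$ be trapped solutions for two angles $\theta\ne\widetilde\theta$. Take $\psi$ as in the proof of \eqref{eq:flux}. We test the equation for $u$ with $\psi(s/T)\widetilde u$ and the equation for $\widetilde u$ with $\psi(s/T)u$, conjugate the second identity and subtract. By Lemma~\ref{lem:chan}, both solutions have $L^2$ norm $\mathcal O(\sqrt T)$ on $\{T<s<2T\}$. Hence
\[
(\tan^2\theta-\tan^2\widetilde\theta)\int\psi(s/T)\,\partial_su\,\overline{\partial_s\widetilde u}=\mathcal O(T^{-1/2}).
\]
So $\partial_su\perp\partial_s\widetilde u$ in $L^2$. Moreover $\partial_su\ne0$. Indeed, a function of $x_1$ alone that satisfies the boundary condition is constant, and the only constant solution is zero. An orthogonal family of nonzero vectors in $L^2$ is countable, which proves our claim.

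It follows that (H2) holds for all $\lambda$ if every level set of $\nu\cdot\B$ has zero area. In the convex case this is true because the Gauss map is a diffeomorphism. In the analytic case it is true because $\nu\cdot\B$ is not constant on any component of $\partial\Omega$.

We turn to (H1). For a chord that is transversal at both ends, the normals are opposite exactly when the chord length, as a function of $(x_1,x_2)$, has a critical point. In the convex case this function is strictly concave, so there is at most one such chord. In the analytic case, the failure of (H1) makes it equal to a constant $l>0$ on an open set. By analytic continuation, the components $\Gamma_\pm$ of $\partial\Omega$ containing the two ends satisfy $\Gamma_+=\Gamma_-+l\B$. The normals at corresponding points are opposite, so $\Omega$ lies inside one of these surfaces and outside the other. Then one of them strictly encloses the other, which is impossible for translates.
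\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
We have $E(\lambda;h)=h\int_{-\infty}^\lambda N(\lambda';h)\,d\lambda'$, so it suffices to find the limit of $\int_{\lambda_0}^\lambda\rho_L$, where $\lambda_0$ lies below all the spectra. Write $\one_{(-\infty,\lambda)}=\varphi_0+\varphi_1$ on $[\lambda_0,\infty)$, with $\varphi_0\in C_c^\infty(\R)$ and with $\varphi_1$ bounded and supported in $J$. For $\varphi_0$ we use \eqref{eq:weak}. On $J$, the functions $\rho_L$ and $\n_p$ are uniformly bounded. So \eqref{eq:weak} extends by density to test functions in $L^1(J)$, and in particular to $\varphi_1$.
\end{proof}

\section{Proof of Proposition~\ref{prop:cyl}}

Let $M_L^D(\lambda)$ and $M_L^N(\lambda)$ count the eigenvalues below $\lambda$ of the planar Dirichlet and Neumann operators with unit field in a disc of radius $L$. In the cylinder, $\theta$ takes only the values $0$ and $\pi/2$. By separation of variables, no energy is trapped for $(\pi/2,\infty)$.

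(1) We have $N_L(\lambda,0)=\sum_{j\ge1}M_L^D(\lambda-\pi^2j^2/L^2)$, and each term is nondecreasing in $L$. At $L_j=\pi j/\sqrt{\lambda-1}$, the $j$-th term is $M^D_{L_j}(1)=0$. At $L=L_j+\varepsilon$ it is at least $M_L^D(1+c\varepsilon/L)$, and this is at least $(\frac12-o(1))L^2$. To see the last bound, fix $a<\frac12$ and take the lowest Landau states with angular momenta up to $aL^2$. They are exponentially small near the circle of radius $L$. After a radial cut-off they remain orthogonal, also for the form, and have energies $1+\mathcal O(L^{-\infty})$. The volume term changes by $\mathcal O(\varepsilon L^2)$ between $L_j$ and $L_j+\varepsilon$. Hence
\[
\liminf_{j\to\infty}\big(\rho_{L_j+\varepsilon}(\lambda)-\rho_{L_j}(\lambda)\big)\ge\tfrac12-C\varepsilon ,
\]
and $\rho_L(\lambda)$ has no limit.

(2) For the Neumann problem, $N_L(1,0)=\sum_{j\ge0}M_L^N(1-\pi^2j^2/L^2)$. The sum over $j\ge1$ is the counting function of the problem with the Dirichlet condition on the two flat faces and the Neumann condition on the side. Theorem~\ref{thm:main} applies to that problem. By \eqref{eq:low}, the flat faces contribute nothing to the surface integral at $\lambda=1$, for either boundary condition. So the sum over $j\geq1$ equals $L^2\int_{\partial\Omega}\n_{\theta(p),0}(1)\,dS+o(L^2)$. The remaining term is $M_L^N(1)=\lceil L^2/2\rceil$, by \cite[Theorem~1.1]{FFGKS}. \qed

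\begin{thebibliography}{99}

\bibitem{Ba} M. Baur, Exact eigenvalue counts for the disk, arXiv:2611.38739.

\bibitem{Br} R. M. Brown, The trace of the heat kernel in Lipschitz domains, Trans. Amer. Math. Soc. 339 (1993).

\bibitem{CdV} Y. Colin de Verdi\`ere, L'asymptotique de Weyl pour les bouteilles magn\'etiques, Comm. Math. Phys. 105 (1986).

\bibitem{CFFH} H. D. Cornean, S. Fournais, R. L. Frank, B. Helffer, Sharp trace asymptotics for a class of 2D-magnetic operators, arXiv:1108.0777.

\bibitem{DiSj} M. Dimassi, J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.

\bibitem{DS} E. Doron, U. Smilansky, Semiclassical quantization of chaotic billiards: a scattering theory approach, Nonlinearity 5 (1992).

\bibitem{FFGKS} S. Fournais, R. L. Frank, M. Goffeng, A. Kachmar, M. Sundqvist, Counting negative eigenvalues for the magnetic Pauli operator, arXiv:2307.16079.

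\bibitem{FK} S. Fournais, A. Kachmar, On the energy of bound states for magnetic Schr\"odinger operators, arXiv:0810.0122.

\bibitem{FK2} S. Fournais, A. Kachmar, Counting eigenvalues below the lowest Landau level, arXiv:2406.06411.

\bibitem{Fr} R. L. Frank, On the asymptotic number of edge states for magnetic Schr\"odinger operators, arXiv:math-ph/0603046.

\bibitem{FL} R. L. Frank, S. Larson, Two-term spectral asymptotics for the Dirichlet Laplacian in a Lipschitz domain, J. Reine Angew. Math. 766 (2020).

\bibitem{Iv1} V. Ivrii, The second term of the spectral asymptotics for a Laplace--Beltrami operator on manifolds with boundary, Funct. Anal. Appl. 14 (1980).

\bibitem{Iv2} V. Ivrii, Local spectral asymptotics for 2D-Schr\"odinger operator with strong magnetic field near boundary, arXiv:1005.0244.

\bibitem{Iv3} V. Ivrii, Schr\"odinger operator with strong magnetic field: propagation of singularities and sharper asymptotics, arXiv:1005.0486.

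\bibitem{Ka} A. Kachmar, Weyl asymptotics for magnetic Schr\"odinger operators and de Gennes' boundary condition, arXiv:0709.1032.

\bibitem{KN} A. Kachmar, M. Nasrallah, Semi-classical trace asymptotics for magnetic Schr\"odinger operators with Robin condition, arXiv:1409.4891.

\bibitem{LP} K. Lu, X.-B. Pan, Surface nucleation of superconductivity in 3-dimensions, J. Differential Equations 168 (2000).

\bibitem{MT} A. Morame, F. Truc, Remarks on the spectrum of the Neumann problem with magnetic field in the half-space, J. Math. Phys. 46 (2005).

\bibitem{N} M. Nasrallah, Energy of surface states for 3D magnetic Schr\"odinger operators, arXiv:1409.4888.

\bibitem{NA} M. Nasrallah, I. Almoustafa, Counting eigenvalues below the lowest Landau level: Robin--Dirichlet boundary conditions in an annulus, arXiv:2611.15775.

\bibitem{Pl} \AA. Pleijel, On a theorem by P. Malliavin, Israel J. Math. 1 (1963).

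\bibitem{PSW} T. Poerschke, G. Stolz, J. Weidmann, Expansions in generalized eigenfunctions of selfadjoint operators, Math. Z. 202 (1989).

\bibitem{SV} Yu. Safarov, D. Vassiliev, \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, American Mathematical Society, 1997.

\bibitem{Si} B. Simon, Spectral averaging and the Krein spectral shift, Proc. Amer. Math. Soc. 126 (1998).

\end{thebibliography}

\end{document}
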